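# Strictly ergodic smooth diffeomorphisms with positive entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Herman asked whether a smooth diffeomorphism with positive topological entropy can be strictly ergodic, that is, minimal and uniquely ergodic. We construct $C^\infty$ examples in every dimension at least four, with any prescribed positive entropy.

## 1. Introduction

Hyperbolicity produces orbits with many different statistics. Liang, Sun and Tian [LST] extended Sigmund's results of this kind to ergodic hyperbolic measures of $C^{1+\alpha}$ diffeomorphisms. In particular, apart from a trivial case, points with divergent Birkhoff averages are residual in the support of such a measure.

Does positive entropy alone force a smooth system to have even two orbits with different statistics? This question goes back to Herman and Katok in the late 1970s [K2]. It is recorded in [K1, p. 141] as Herman's question whether, for diffeomorphisms, positive topological entropy is compatible with minimality or strict ergodicity. The best previous results are the following.

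* A $C^{1+\alpha}$ surface diffeomorphism with positive entropy has a horseshoe, so it is neither minimal nor uniquely ergodic (Katok [K1]).
* There is a minimal analytic diffeomorphism of a closed four-manifold with positive entropy (Herman [H]). It is not uniquely ergodic.
* Strictly ergodic systems with positive entropy exist among subshifts (Hahn and Katznelson [HK]) and among homeomorphisms of manifolds (Béguin, Crovisier and Le Roux [BCL], building on Rees [R]).
* In every dimension at least three there are $C^\infty$ diffeomorphisms whose ergodic measures have only the entropies $0$ and $h>0$ (Lin and Tian [LT]). This disproves Katok's intermediate entropy conjecture. These examples have an open set of fixed points, and hence uncountably many ergodic measures.

To our knowledge, no uniquely ergodic smooth diffeomorphism of a closed manifold with positive entropy was known, minimal or not. Write $\mathbb T=\mathbb R/\mathbb Z$.

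**Theorem.** *Let $N$ be a closed connected manifold of dimension at least three, and let $0<h<\infty$. There is a $C^\infty$ diffeomorphism $f$ of $\mathbb T\times N$, isotopic to the identity, which is minimal and uniquely ergodic and has $h_{\rm top}(f)=h$.*

In particular, such diffeomorphisms exist on $\mathbb T^d$ for all $d\ge4$. For these maps, the Birkhoff averages of every continuous function converge uniformly to a constant. There are no irregular points, although the invariant measure has full support and positive entropy. No value in $[0,h)$, not even zero, is the entropy of an invariant measure. Suspension gives strictly ergodic $C^\infty$ flows with positive entropy in all dimensions at least five.

We do not settle dimension three, and we do not claim that the invariant measure is a volume.

### Idea of the proof

We approximate $f$ by skew products over periodic circle maps. On three intervals of the circle, the return map to the fibre equals $G$, the identity and $G^{-1}$, where $G$ has a horseshoe.

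A small perturbation of the base makes every orbit spend almost all its time iterating $G$ and $G^{-1}$. On suitable intervals the new return map is a commutator $W=R^{-1}G^{-L}RG^L$, the identity, or $W^{-1}$.

The key observation is that $W$ has both a horseshoe, with almost no loss of entropy per unit time, and a *global first integral* whose critical points we can place on orbits with typical statistics. A small drift along the gradient of this integral destroys the invariant measures of $W$ with atypical statistics. The resulting map replaces $G$, and the procedure repeats.

The approximation scheme and its Baire category form follow Anosov–Katok [AK] and Fathi–Herman [FH]. A monotone drift is used to remove invariant measures in [LT]. Lemma 4 is a fibre-preserving analogue of the "plugins" of Berger, Gourmelon and Helfter [BGH], and its proof borrows their strategy of passing to a closed space of vector fields.

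### Conventions and tools

Put $n=\dim N$ and $M=\mathbb T\times N$. Spaces of smooth maps carry the $C^\infty$ topology. Let $\mathcal D$ be the group of diffeomorphisms of $N$ isotopic to the identity. A *skew product* is a map $(\theta,z)\mapsto(b(\theta),g(\theta)z)$, where $b$ is an orientation-preserving circle diffeomorphism and $g:\mathbb T\to\mathcal D$ is smooth.

We write $\mathcal M(f)$ for the set of invariant probability measures. Distances $d$ between measures are Wasserstein-1 distances. This metric is convex and induces the weak* topology.

Besides the ergodic theorem, the variational principle and standard differential topology, we use one result.

**Upper semicontinuity of entropy** (Yomdin [Y], Newhouse [N]). *If $f_i\to f$ in $\mathrm{Diff}^\infty(M)$, $\mu_i\in\mathcal M(f_i)$ and $\mu_i\to\mu$, then*
$$\limsup_i h_{\mu_i}(f_i)\le h_\mu(f).\tag{1}$$

A smooth $\mathcal D$-valued map on an interval is smoothly homotopic to the constant map $\mathrm{id}$. Cutting off this homotopy gives the following extension property.

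**(E)** Smooth $\mathcal D$-valued maps defined near finitely many disjoint compact arcs of $\mathbb T$ agree on those arcs with a null-homotopic smooth loop $\mathbb T\to\mathcal D$. The loop can be taken equal to $\mathrm{id}$ outside any given neighbourhood of the arcs.

## 2. Horseshoes and first integrals

Fix a chart of $N$ diffeomorphic to $\mathbb R^n$, with coordinates $(\xi,\eta,y)\in\mathbb R\times\mathbb R\times\mathbb R^{n-2}$. A *box* is a set
$$B=[-r,r]^2\times[-\kappa,\kappa]^{n-2}.$$
We call $\kappa$ its thickness.

A *pattern* on $B$ with $m\ge2$ symbols consists of a number $\lambda>1$ and pairs $(\xi_a,\eta_a)$ indexed by a set $\mathcal A$ of size $m$. We require the intervals $P_a=\xi_a+[-r/\lambda,r/\lambda]$ to be pairwise disjoint and contained in $(-r,r)$. We require the same of the intervals $Q_a=\eta_a+[-r/\lambda,r/\lambda]$. The *strips* and *branches* of the pattern are
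$$B_a=B\cap\{\xi\in P_a\},\qquad A_a(\xi,\eta,y)=\big(\lambda(\xi-\xi_a),\ \eta_a+\eta/\lambda,\ y\big).$$

We call $B$ a *horseshoe box* for $G\in\mathcal D$ if:

* **(H1)** $B\cap G^{-1}B=\bigcup_aB_a$, and $G=A_a$ on $B_a$.
* **(H2)** If $z\in B$ and $G^kz\in B$ with $k\geq 1$, then $G^jz\in B$ for $0\le j\le k$.

Both properties persist when the thickness is decreased. They imply that $B\cap G^{-L}B$ is the union of $m^L$ strips $B_w$, $w\in\mathcal A^L$. On these strips $G^L$ is given by a pattern with expansion $\Lambda=\lambda^L$, whose data we denote by $\xi_w,\eta_w,P_w,Q_w$. On its maximal invariant set in $B$, the map $G$ is the product of the full $m$-shift and the identity of a cube.

**Lemma 1 (drift).** *Let $W\in\mathcal D$, and let $\ell:N\to\mathbb R$ be smooth with $\ell\circ W=\ell$. Let $B$ be a box with a pattern. Suppose that $\ell=y_1$ near $B$ and that $W=A_a$ near each $B_a$. Put $Z=\bigcup_aB_a$.*

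*There is a smooth flow $D_t$, fixing $Z\cup\operatorname{Crit}\ell$ pointwise, such that for each $t>0$ the map $G=WD_t$ has the following properties.*

1. *Every $G$-invariant probability is carried by $Z\cup\operatorname{Crit}\ell$.*
2. *After its thickness is decreased, $B$ is a horseshoe box for $G$, with the same pattern.*

*Proof.* Choose a Riemannian metric that is Euclidean near $B$, and a smooth function $\psi\ge0$ vanishing exactly on $Z$. Let $D_t$ be the flow of $\psi\nabla\ell$. The function
$$\Delta=\ell\circ G-\ell=\ell\circ D_t-\ell$$
is nonnegative and vanishes exactly on $Z\cup\operatorname{Crit}\ell$. Its integral against any invariant probability is zero. This proves the first assertion.

Let $V$ be an open neighbourhood of $B$ with $\ell=y_1$ near $\overline V$. Since the flow fixes $Z$, we can choose disjoint open neighbourhoods $V_a\subset V$ of the strips such that:

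* on $V_a$ we have $G(\xi,\eta,y)=A_a(\xi,\eta,y+\Delta e_1)$, where $e_1=(1,0,\dots,0)$;
* $G(V_a)\subset V$;
* $|\xi|<r$ on $V_a$, and $|\eta|<r$ on $G(V_a)$.

By compactness, $\Delta\ge\Delta_0>0$ on $\overline V\setminus\bigcup V_a$. Let $\hat B\subset B$ be obtained by decreasing the thickness below $\Delta_0/2$.

Suppose that $z_j=G^jz_0$ and $z_0,z_k\in\hat B$. Then
$$\sum_{0\le j<k}\Delta(z_j)=\ell(z_k)-\ell(z_0)<\Delta_0.$$
By induction, $z_j\in\bigcup V_a$ for $0\le j<k$. Hence $|\xi|,|\eta|<r$ at $z_j$ for $0<j<k$. Along the segment, $y_1$ is monotone and the other coordinates of $y$ are constant. So all $z_j$ lie in $\hat B$, which is (H2).

For $k=1$ we get $z_0\in V_a$ and $|\lambda(\xi-\xi_a)|\le r$ for some $a$, so $z_0\in\hat B_a$. Conversely, $G=A_a$ on $\hat B_a$. This is (H1). ∎

**Lemma 2.** *For every $m\ge2$, some $G\in\mathcal D$ has a horseshoe box with $m$ symbols.*

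*Proof.* Take any box $B$ with a pattern of $m$ symbols. By the disc theorem, there is a compactly supported isotopy $\Phi_t$ of $\mathbb R^2$, starting at the identity, such that $\Phi_1$ agrees with the planar part of $A_a$ near $P_a\times[-r,r]$ for every $a$. Put
$$W(\xi,\eta,y)=(\Phi_{\chi(y)}(\xi,\eta),y),$$
where $\chi$ is a compactly supported cutoff equal to $1$ near $[-\kappa,\kappa]^{n-2}$. Extend $W$ by the identity. Choose $\ell$ equal to $y_1$ near $B\cup\operatorname{supp}W$, and apply Lemma 1. ∎

Now let $B$ be a horseshoe box for $G$. Choose $r'<r''<r$ such that all $P_a$ and $Q_a$ lie in $(-r',r')$. Put
$$B'=[-r',r']^2\times[-\tfrac\kappa3,\tfrac\kappa3]^{n-2},\qquad B''=[-r'',r'']^2\times[-\tfrac{2\kappa}3,\tfrac{2\kappa}3]^{n-2}.$$
As in Lemma 2, choose $R\in\mathcal D$, supported in $B''$ and preserving $y$, such that
$$R(\xi,\eta,y)=(-\eta,\xi,y)\quad\text{near }B'.\tag{2}$$
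The map $R$ does not depend on the integer $L$ below.

**Lemma 3 (the commutator).** *Let $L\ge1$ and $W=R^{-1}G^{-L}RG^L$.*

1. *There is a pattern on $B'$, indexed by $\mathcal A^L\times\mathcal A^L$, such that $W$ equals the corresponding branch near each strip $B'_{w,w'}$. Every $z\in B'_{w,w'}$ satisfies $z\in B_w$ and $RG^Lz\in G^LB_{w'}$.*
2. *Given $w_0\in\mathcal A^L$, there is a smooth $W$-invariant function $\ell:N\to\mathbb R$, equal to $y_1$ near $B'$, with finitely many critical points. Each critical point lies in $B_{w_0}$ and is fixed by both $R$ and $G^{-L}RG^L$.*

*Proof.* For the first assertion, take expansion $\Lambda^2$ and
$$\xi_{w,w'}=\xi_w+\eta_{w'}/\Lambda,\qquad \eta_{w,w'}=-\xi_{w'}+\eta_w/\Lambda.$$
The intervals of radius $r'/\Lambda^2$ about these points lie, respectively, in
$$\xi_w+Q_{w'}/\Lambda\subset P_w\qquad\text{and}\qquad-\xi_{w'}+Q_w/\Lambda\subset-P_{w'}.$$
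Each family is therefore disjoint and contained in $(-r',r')$, so we have a pattern.

A point $z=(\xi,\eta,y)\in B'_{w,w'}$ lies in the interior of $B_w$. Its successive images are
$$\begin{aligned}
G^Lz&=\big(\Lambda(\xi-\xi_w),\ \eta_w+\eta/\Lambda,\ y\big)\in B',\\
RG^Lz&=\big(-\eta_w-\eta/\Lambda,\ \Lambda(\xi-\xi_w),\ y\big)\in\operatorname{int}G^LB_{w'},\\
G^{-L}RG^Lz&=\big(-\eta_{w,w'}-\eta/\Lambda^2,\ \Lambda^2(\xi-\xi_{w,w'}),\ y\big)\in B',\\
Wz&=\big(\Lambda^2(\xi-\xi_{w,w'}),\ \eta_{w,w'}+\eta/\Lambda^2,\ y\big).
\end{aligned}$$
The same formulas hold near the strip. This proves the first assertion.

For the second, consider the function $y_1$ on $\operatorname{int}B$ and the function $y_1\circ G^L$ on $G^{-L}(\operatorname{int}B)$. They agree on the overlap, since it lies in $\bigcup B_w$, where $G^L$ preserves $y$. Together they define a function without critical points near
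$$S=B''\cup G^{-L}B''.$$
Extend it from a smaller neighbourhood of $S$ to a Morse function $\ell$ on $N$. Any such extension is preserved by $R$, which is supported in $B''$. It is also preserved by $G^{-L}RG^L$, which is supported in $G^{-L}B''$. So it is preserved by $W$.

We claim that $N\setminus S$ is connected. The set $S$ is a union of two closed topological balls. Their intersection is the disjoint union of the rectangular blocks $B''\cap\{|\xi-\xi_w|\le r''/\Lambda\}$. Since $n-2\ge1$, the Mayer–Vietoris sequence gives $\check H^{n-1}(S;\mathbb Z/2)=0$. By Alexander–Poincaré duality, $H_1(N,N\setminus S;\mathbb Z/2)=0$. As $N$ is connected, the claim follows.

The set $B_{w_0}\setminus S$ has nonempty interior, because it contains all points of $B_{w_0}$ with $y_1>2\kappa/3$. Compactly supported diffeomorphisms of the connected manifold $N\setminus S$ act transitively on its finite subsets of a given size. Composing $\ell$ with such a diffeomorphism, we place all critical points in $B_{w_0}\setminus S$. Both $R$ and $G^{-L}RG^L$ are the identity there. ∎

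## 3. Producing arbitrary loops by small perturbations

A *passage* over a compact interval $J$ is a pair of smooth maps $v:J\to(0,\infty)$ and $g:J\to\mathcal D$, with $v$ constant and $g=\mathrm{id}$ near each endpoint. Its *crossing time* is $T=\int_Jd\theta/v$.

Let $\theta(s)$, $0\le s\le T$, solve $\dot\theta=v(\theta)$, starting from the left endpoint. The *holonomy* of the passage is the smooth loop
$$\mathbb T\ni\tau\longmapsto\prod_{s\in(\tau+\mathbb Z)\cap[0,T]}g(\theta(s)).$$
Here and below, later factors stand on the left. A passage is *small* if $(v,g)$ is $C^\infty$-close to $(0,\mathrm{id})$.

We use the following way of slowing down.

**(S)** On a fixed interval, two constant speeds $c_1,c_2>0$ can be joined by a positive smooth function whose crossing time is any prescribed sufficiently large number. Its $C^k$ norm is at most $C_k\max(c_1,c_2)$, with $C_k$ independent of the speeds and of the crossing time.

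To see this, interpolate using a fixed cutoff and multiply by $1-t\chi$. Here $0\le t<1$, and $0\le\chi\le1$ is a fixed bump function, supported in the interior and equal to $1$ on a subinterval. The crossing time increases continuously to infinity as $t\to1$. If $c_1=c_2=c$, every crossing time at least $|J|/c$ occurs.

**Lemma 4.** *Let $J$ be a compact interval and $\mathcal N$ a neighbourhood of $(0,\mathrm{id})$. There is $c_0>0$ such that, for every $0<c<c_0$, every null-homotopic smooth loop $\Gamma:\mathbb T\to\mathcal D$ is the holonomy of a passage in $\mathcal N$ over $J$ with $v=c$ near the endpoints and crossing time congruent to $|J|/c$ modulo $1$.*

*Proof.* Call a loop *realizable* if, over every compact interval, it is the holonomy of arbitrarily small passages.

It suffices to show that all null-homotopic loops are realizable. Indeed, we can then realize $\Gamma$ over the middle third of $J$ and use (S), with $g=\mathrm{id}$, on the outer thirds. We give the first third an integer crossing time and use the last to adjust the total. The required bound on $c$ depends only on $J$ and $\mathcal N$.

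*(a) Pointwise products of realizable loops are realizable.* Place the passages over disjoint subintervals. Join them by (S), so that each begins at an integer time.

*(b) Constant loops are realizable.* Let $C_\theta$, $\theta\in\mathbb R$, be an isotopy from $\mathrm{id}$ to $C$ that is locally constant outside the middle third of the interval. Take $v=c$ and $g(\theta)=C_{\theta+c}C_\theta^{-1}$. The product telescopes to $C$, and the passage tends to $(0,\mathrm{id})$ as $c\to0$.

*(c) Suppose that $\Gamma=\Gamma_k'\Sigma_k\Gamma_k''$ for all $k$, where $\Gamma_k',\Gamma_k''$ are realizable and $\Sigma_k\to\mathrm{id}$. Then $\Gamma$ is realizable.*

On a subinterval fix an arbitrarily small constant speed, with crossing time greater than $4$. Choose a cutoff $\chi:\mathbb R\to[0,1]$ equal to $0$ for $s\le2$ and to $1$ for $s\ge3$. Using a Riemannian exponential map, define for large $k$
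$$\Pi_k(s)z=\exp_z\big(\chi(s)\exp_z^{-1}(\Sigma_k(s)z)\big),\qquad g_k(\theta(s))=\Pi_k(s+1)\Pi_k(s)^{-1}.$$
Then $g_k=\mathrm{id}$ for $s\le1$ and for $s\ge3$, and the holonomy telescopes to $\Sigma_k$. Since the speed is fixed, $g_k\to\mathrm{id}$. Fix a large $k$ and concatenate with small passages for $\Gamma_k''$ and $\Gamma_k'$, as in (a). This proves (c).

In particular, limits of realizable loops are realizable: if $\Gamma_k\to\Gamma$, write $\Gamma=(\Gamma\Gamma_k^{-1})\Gamma_k$.

*(d) For every smooth family $X=(X_\tau)_{\tau\in\mathbb T}$ of vector fields on $N$, the loops of time-$t$ maps $\tau\mapsto e^{tX_\tau}$ are realizable for all $t\in\mathbb R$.*

Let $\mathfrak L$ be the set of families with this property. It is a closed linear subspace by (a), (c) and the formula
$$e^{t(X+Y)}=\lim_{k\to\infty}\big(e^{tX/k}e^{tY/k}\big)^k,$$
which holds in the $C^\infty$ topology.

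Consider an open solid torus $S^1\times\mathbb R^{n-1}$ embedded in $N$, with coordinates $(x,u)$. Call a vector field $Y$ on $S^1$ *shrinkable* if, for each $\varepsilon>0$, some orientation-preserving circle diffeomorphism carries $Y$ to $\varepsilon Y$.

Let $X=a(\tau,u)Y$, with $Y$ shrinkable and $a$ compactly supported. Cut off an isotopy to the circle diffeomorphism in the variable $u$, away from the support of $a$. This gives $C_\varepsilon\in\mathcal D$ with $(C_\varepsilon)_*X=\varepsilon X$. Thus
$$e^{tX}=C_\varepsilon^{-1}e^{\varepsilon tX}C_\varepsilon,$$
and (b) and (c) give $X\in\mathfrak L$.

On $S^1=\mathbb R\cup\{\infty\}$, with affine coordinate $\zeta$, the smooth fields $\partial_\zeta$ and $\zeta^2\partial_\zeta$ are shrinkable by dilations. Their sum vanishes nowhere. Every nowhere vanishing field on the circle is smoothly conjugate to a constant multiple of this sum, and every field is a difference of nowhere vanishing ones. Hence shrinkable fields span all vector fields on $S^1$.

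Fourier expansion in the angular coordinate $x$ now shows that $\mathfrak L$ contains every compactly supported family $a(\tau,x,u)\partial_x$. Every point of $N$ lies in $n$ embedded solid tori whose fields $\partial_x$ form a frame near that point. A partition of unity proves (d).

Finally, a smooth homotopy from $\mathrm{id}$ to $\Gamma$ is generated by time-dependent families $X^t$, $0\le t\le1$. In the $C^\infty$ topology,
$$\Gamma=\lim_{k\to\infty}e^{X^{(k-1)/k}/k}\cdots e^{X^{1/k}/k}e^{X^0/k}.$$
So $\Gamma$ is realizable by (a), (c) and (d). ∎

## 4. The inductive step

Fix $h>0$. A *model* is a skew product
$$F(\theta,z)=(\theta+p/q,\ g(\theta)z),\qquad q\ge1,\quad\gcd(p,q)=1,$$
with the following properties and data:

* $g=\mathrm{id}$ outside a compact subset of $I=(0,1/q)$;
* there are disjoint compact intervals $J^+<J^0<J^-$ in $I$ on which $g$ equals $G$, $\mathrm{id}$ and $G^{-1}$, respectively;
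* $G$ has a horseshoe box $B$ with $m>e^{qh}$ symbols;
* points $\theta^\pm\in\operatorname{int}J^\pm$ are marked.

Let $\mathcal M^*(F)$ be the set of invariant probabilities carried by the fibres over the orbits of $\theta^+$ and $\theta^-$. It is compact and convex.

A *stage* is a map $f=\Psi F\Psi^{-1}$, together with a choice of the model $F$ and of the skew product $\Psi$. Put $\mathcal M^*(f)=\Psi_*\mathcal M^*(F)$. Every stage satisfies
$$h_{\rm top}(f)\ge\frac{\log m}{q}>h.\tag{3}$$
By Lemma 2 and (E), there is a model with $q=1$ that is isotopic to the identity.

When the base map has period $q$, the *return map* over $\theta$ is the restriction of the $q$-th iterate to the fibre over $\theta$. The next lemma allows us to recognize a stage from its return maps.

**Lemma 5.** *Let $F$ be a skew product over the rotation by $p/q$, in lowest terms, whose return maps are the identity near $\theta=0$. Then $F$ is conjugate, by a skew product covering the identity, to $(\theta,z)\mapsto(\theta+p/q,g(\theta)z)$, where $g(\theta)$ is the return map of $F$ for $\theta\in[0,1/q]$ and is the identity elsewhere.*

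*Proof.* Let $\rho(\theta,z)=(\theta+p/q,z)$. Over a small neighbourhood of $jp/q$, for $0\le j<q$, define a conjugacy by $F^j\rho^{-j}$. Extend it by (E), with support over the set where the return maps are the identity. After this conjugation, $F=\rho$ over a neighbourhood of the orbit of $0$, and no return map has changed.

Now put $\Psi=F^{-j}\rho^j$ over $[0,1/q]-jp/q$, for $0\le j<q$. These maps are the identity near the endpoints, so they fit together smoothly. The map $\Psi^{-1}F\Psi$ equals $\rho F^q$ over $[0,1/q]$ and equals $\rho$ elsewhere. ∎

**Proposition 6.** *Let $f$ be a stage, $\mathcal U\subset\mathrm{Diff}^\infty(M)$ an open neighbourhood of $f$, and $\varepsilon>0$. Let $O\subset M$ be an open set whose projection to $\mathbb T$ meets every base orbit of $f$. There is a stage $f'\in\mathcal U$ such that:*

* *(i) every measure in $\mathcal M(f')$ is within $\varepsilon$ of $\mathcal M^*(f)$;*
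* *(ii) $\operatorname{diam}\mathcal M^*(f')<\varepsilon$;*
* *(iii) $h_\mu(f')<h+\varepsilon$ for all $\mu\in\mathcal M^*(f')$;*
* *(iv) $\mu(O)>0$ for all $\mu\in\mathcal M^*(f')$;*
* *(v) every base orbit of $f'$ is $\varepsilon$-dense in $\mathbb T$.*

*Proof.* After conjugating and decreasing $\varepsilon$, we may assume that $f$ is a model $F$. Put $\gamma=\varepsilon/10$. We will choose, in this order, a box and some intervals, a speed $c$, four passages, a large integer $L$, and a small drift time $t$.

### Step 1. Good words and preliminary choices

For $z\in N$ define
$$e^\pm(z)=\frac1q\sum_{j=0}^{q-1}\delta_{F^j(\theta^\pm,z)},\qquad E_L^\pm(z)=\frac1L\sum_{k=0}^{L-1}e^\pm(G^{\pm k}z).$$
Thus $E_L^\pm(z)$ is the empirical measure of the $F$-orbit segment of length $qL$ starting at $(\theta^\pm,z)$. Every limit of such measures as $L\to\infty$ lies in $\mathcal M^*(F)$. Hence
$$\sup_{z\in N}d\big(E_L^\pm(z),\mathcal M^*(F)\big)\longrightarrow0.\tag{4}$$

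Let $\nu$ be the uniform Bernoulli measure on the horseshoe of $G$ in $B\cap\{y=0\}$, and put $\mu^\pm=\int e^\pm\,d\nu$. Call $w\in\mathcal A^L$ *good* if
$$d(E_L^+(z),\mu^+)<\gamma\quad\text{and}\quad d(E_L^-(G^Lz),\mu^-)<\gamma\qquad\text{for all }z\in B_w.\tag{5}$$

If the thickness $\kappa$ is small enough, the proportion of good words tends to $1$ as $L\to\infty$. Indeed, for $z,z'\in B_w$ and $0\le k\le L$,
$$\operatorname{dist}(G^kz,G^kz')\le\mathrm{const}\cdot(\lambda^{-k}+\lambda^{k-L}+\kappa).$$
The maps $e^\pm$ are Lipschitz. So, for small $\kappa$ and large $L$, each empirical measure in (5) varies by less than $\gamma/2$ over $B_w$. By the ergodic theorem for $G$ and $G^{-1}$, and the invariance of $\nu$, both inequalities hold with $\gamma/2$ on a set of $\nu$-measure tending to $1$. Since $\nu(B_w)=m^{-L}$ for every $w$, the assertion follows.

Fix such a thickness, and then fix $B'$ and $R$ as in (2).

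Choose small compact intervals $K^\pm\subset\operatorname{int}J^\pm$ around $\theta^\pm$, and shrink $\mathcal U$, so that
$$d\Big(\frac1q\sum_{j=0}^{q-1}\delta_{\tilde F^j(\theta,z)},\ e^\pm(z)\Big)<\gamma\qquad(\tilde F\in\mathcal U,\ \theta\in K^\pm,\ z\in N).\tag{6}$$

Choose disjoint compact intervals $K_1<K_*<K_2$ in $I$, to the left of the support of $g$. Put $K_3=J^0$, and choose a compact interval $K_4\subset I$ to the right of the support of $g$. Their order is
$$K_1<K_*<K_2<K^+<K_3<K^-<K_4.$$
By the hypothesis on $O$, we can choose $K_*$ so that
$$(K_*+j_*p/q)\times O_N\subset O\tag{7}$$
for some $0\le j_*<q$ and some open ball $O_N\subset N$. Choose $C\in\mathcal D$ with $C(B)\subset O_N$.

### Step 2. Perturbing the base

Let $v$ be a positive smooth $1/q$-periodic function on $\mathbb T$. Let $\varphi_s$ be the flow of $v\partial_\theta$, and let $T$ be the crossing time of $I$. Suppose that
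$$q':=qT\in\mathbb N,\qquad pq'\equiv-1\pmod q.\tag{8}$$
Put $p'=(pq'+1)/q$ and $b(\theta)=\varphi_{1/q}(\theta)+p/q$.

Use the coordinate $s\in\mathbb R/q'\mathbb Z$ given by $\theta=\varphi_s(0)$. In this coordinate $b$ is translation by $pT+1/q=p'$. Since $p'q-pq'=1$, the map $b$ has period $q'$, and $b^q$ is translation by $1$.

Each base orbit therefore has exactly one point $s=\tau\in[0,1)$, which we call its *phase*. Its points in $I$ are the points $s=\tau+k\in(0,T)$. Starting from $\tau$, they are visited in increasing order, at the times $kq<q'$.

Consequently, if $\tilde g=\mathrm{id}$ outside a compact subset of $I$, the return map of the skew product $(b,\tilde g)$ over $\tau$ is
$$\prod_{0<\tau+k<T}\tilde g(\varphi_{\tau+k}(0)).\tag{9}$$

### Step 3. Making the return map a commutator

Start with $\tilde g=g$ and $v=c$, where $1/c$ is a large integer with $p/c\equiv-1\pmod q$. Then (8) holds.

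Choose three indices $k$ for which $c(\tau+k)$ lies in $K^+$, $K_3$ and $K^-$, respectively, for all $\tau\in[0,1]$. Cutting (9) at these indices writes it as $H_4H_3H_2H_1$, with each $H_i$ a smooth function of $\tau$.

We make two modifications.

* Over $K_i$, for $i=1,\dots,4$, insert a passage given by Lemma 4.
* Over each of $K^+$ and $K^-$, keep $g$ and use (S) to increase the crossing time by exactly $L\in\mathbb N$.

Extend the new $v$ with period $1/q$, and keep $\tilde g=\mathrm{id}$ outside $I$. Denote the resulting skew product by $F_L$.

All crossing times have changed by integers. Hence (8) still holds, and the orbit of phase $\tau$ visits the same points of $I$ outside these six intervals as before. It makes exactly $L$ additional visits to each of $K^\pm$. The return map of $F_L$ over $\tau$ is therefore
$$\Gamma_4H_4\,G^{-L}\,H_3\Gamma_3H_2\,G^L\,H_1\Gamma_2\Gamma_1.\tag{10}$$
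Here $\Gamma_i(\tau)$ is the holonomy of the $i$-th passage evaluated at $\tau-(\min K_i)/c$. By Lemma 4, the $\Gamma_i$ can be any null-homotopic loops.

Choose disjoint compact intervals $\Theta^*<\Theta^+<\Theta^0<\Theta^-$ in $(0,1)$, and put
$$(R_1,R_2,R_3)=\begin{cases}(\mathrm{id},R,R^{-1})&\text{on }\Theta^+,\\(\mathrm{id},\mathrm{id},\mathrm{id})&\text{on }\Theta^*\cup\Theta^0,\\(R,R^{-1},\mathrm{id})&\text{on }\Theta^-.\end{cases}$$
By (E), we can prescribe on these four intervals
$$\Gamma_1=C,\qquad\Gamma_2=H_1^{-1}R_1C^{-1},\qquad\Gamma_3=H_3^{-1}R_2H_2^{-1},\qquad\Gamma_4=R_3H_4^{-1}.$$
There (10) becomes $R_3G^{-L}R_2G^LR_1$. With $W=R^{-1}G^{-L}RG^L$, this equals $W$ on $\Theta^+$, the identity on $\Theta^*\cup\Theta^0$, and $W^{-1}$ on $\Theta^-$.

The constant $c_0$ in Lemma 4 does not depend on the loops, and the bounds in (S) do not depend on $L$. We can thus fix $c$, and then the four passages, so that **$F_L\in\mathcal U$ for every $L$**. We also arrange that $\max v<\varepsilon$, that $c<\min K_1$, and that $3c<|K_*|$. The new period is
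$$q'=2qL+\mathrm{const}.\tag{11}$$

### Step 4. The statistics of all orbits

Consider an $F_L$-orbit segment of length $q'$ starting over any phase $\tau$, at any point of the fibre. Let $z^+$ and $z^-$ be its fibre coordinates just before the factors $G^L$ and $G^{-L}$ of (10) are applied.

Each of these two factors corresponds to $L$ consecutive blocks of $q$ iterates, every block starting over $K^+$ or $K^-$, respectively. By (11), only a bounded number of iterates remain. It follows from (6) that, for large $L$, the empirical measure $E$ of every such segment satisfies
$$d\Big(E,\ \tfrac12E_L^+(z^+)+\tfrac12E_L^-(z^-)\Big)<2\gamma.\tag{12}$$

Every $F_L$-invariant probability is an average of these empirical measures. By (4) and convexity, for large $L$,
$$d(\mu,\mathcal M^*(F))\le3\gamma\qquad\text{for all }\mu\in\mathcal M(F_L).\tag{13}$$

### Step 5. Adding the drift

Put $m'=\lfloor e^{hq'}\rfloor+1$. For large $L$ there are at least $m^{2L}/4$ pairs of good words. Since $m>e^{qh}$, equation (11) shows that this number eventually exceeds $m'$. Fix $L$ so large that this holds, that (12) and (13) hold, and that
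$$h<\frac{\log m'}{q'}<h+\varepsilon.\tag{14}$$

Select $m'$ pairs of good words, and let $Z$ be the union of their strips $B'_{w,w'}$. Take $\ell$ from Lemma 3, with $w_0$ good. Apply Lemma 1 to $W$, $\ell$ and the selected pattern on $B'$, and let $D_t$ be the resulting flow.

Choose a cutoff $\chi$ supported in the interior of $\Theta^+\cup\Theta^-$ and equal to $1$ near points $\tau^\pm\in\Theta^\pm$. Let $\Xi_t$ be the skew product covering the identity whose fibre map over the point with coordinate $s$ is
$$D_{t\chi(s)}\ \ \text{for }s\in\Theta^+,\qquad WD_{-t\chi(s)}W^{-1}\ \ \text{for }s\in\Theta^-,\qquad\mathrm{id}\ \ \text{otherwise}.$$
Define $f'=F_L\circ\Xi_t$, with $t>0$ small.

The return map of $f'$ is $G'=WD_t$ near $\tau^+$. It is $D_{-t}W^{-1}=(G')^{-1}$ near $\tau^-$, and it is the identity on $\Theta^*\cup\Theta^0$. By Lemma 1, $G'$ has a horseshoe box with $m'>e^{q'h}$ symbols. Move the origin of the $s$-coordinate into the interior of $\Theta^*$, rescale the circle, and apply Lemma 5. This shows that $f'$ is a stage, with marked points $\tau^\pm$.

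As $t\to0$ we have $f'\to F_L$, and all limits of $f'$-invariant measures are $F_L$-invariant. So for small $t$ we have $f'\in\mathcal U$, and (13) gives (i). Assertion (v) follows from $b^q=\varphi_1$ and $\max v<\varepsilon$.

### Step 6. The measures over the new marked points

Every $G'$-invariant probability is carried by $Z\cup\operatorname{Crit}\ell$. It is therefore also carried by the image of this set, which is $W(Z)\cup\operatorname{Crit}\ell$.

It follows that each $\mu\in\mathcal M^*(f')$ is an average of empirical measures of segments of length $q'$ whose starting points appear in the table below. The map $\Xi_t$ fixes these starting points, so the segments are also $F_L$-segments. Lemma 3 and Step 3 give their coordinates $z^\pm$.

| Starting point | $z^+$ | $z^-$ |
|---|---|---|
| $(\tau^+,z)$, with $z\in B'_{w,w'}\subset Z$ | $z\in B_w$ | $RG^Lz\in G^LB_{w'}$ |
| $(\tau^-,Wz)$, with $z\in B'_{w,w'}\subset Z$ | $G^{-L}RG^Lz\in B_{w'}$ | $G^Lz\in G^LB_w$ |
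| $(\tau^\pm,z)$, with $z\in\operatorname{Crit}\ell$ | $z\in B_{w_0}$ | $G^Lz\in G^LB_{w_0}$ |

All words in the table are good. By (5) and (12), every $\mu\in\mathcal M^*(f')$ is within $3\gamma$ of $\frac12(\mu^++\mu^-)$. This proves (ii).

The finitely many critical points are fixed by $G'$. On its maximal invariant set in $Z$, the map $G'$ is the product of the full $m'$-shift and the identity of a cube. So all invariant measures of $G'$ and of its inverse have entropy at most $\log m'$. With (14), this proves (iii).

Finally, every starting point in the table has fibre coordinate in $B$. After the segment crosses $K_1$, its fibre coordinate lies in $C(B)\subset O_N$, and it stays unchanged until the segment reaches $K_2$. Since $3c<|K_*|$, the segment visits the middle third of $K_*$. After $j_*$ further iterates its base point lies in $K_*+j_*p/q$. By (7), the segment meets $O$. Hence $\mu(O)\ge1/q'$ for every $\mu\in\mathcal M^*(f')$, which proves (iv). ∎

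## 5. Proof of the theorem

Let $\mathcal K$ be the closure of the set of stages in $\mathrm{Diff}^\infty(M)$. It is a nonempty closed subset of a Polish space, and hence a Baire space. By (1), (3) and the variational principle,
$$h_{\rm top}(f)\ge h\qquad\text{for all }f\in\mathcal K.\tag{15}$$

Let $(O_k)_{k\ge1}$ be a basis of nonempty open subsets of $M$. For a diffeomorphism $f$ and a compact set $\mathcal C\subset\mathcal M(f)$, say that $(f,\mathcal C)$ has property $\mathsf P_k$ if
$$\operatorname{diam}\mathcal C<1/k,\qquad\sup_{\mu\in\mathcal C}h_\mu(f)<h+1/k,\qquad\mu(O_k)>0\ \text{ for all }\mu\in\mathcal C.$$
Let $\mathcal O_k$ be the set of diffeomorphisms $f$ for which $(f,\mathcal M(f))$ has property $\mathsf P_k$.

**Claim.** *Suppose that $(f,\mathcal C)$ has property $\mathsf P_k$ and that $f_i\to f$. Suppose also that every accumulation point of every sequence $\mu_i\in\mathcal M(f_i)$ lies in $\mathcal C$. Then $f_i\in\mathcal O_k$ for all large $i$.*

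Otherwise, one of the three conditions fails along a subsequence. If it is the first, compactness gives two measures in $\mathcal C$ at distance at least $1/k$. If it is the second, (1) gives a measure in $\mathcal C$ of entropy at least $h+1/k$. If it is the third, we obtain a measure in $\mathcal C$ that vanishes on the open set $O_k$. Each case contradicts $\mathsf P_k$, and the claim is proved.

Taking $\mathcal C=\mathcal M(f)$ in the claim shows that $\mathcal O_k$ is open.

We now show that $\mathcal O_k\cap\mathcal K$ is dense in $\mathcal K$. Let $\mathcal U$ be an open set meeting $\mathcal K$. It contains a stage. Apply Proposition 6 three times.

1. By (v), with $O=M$, there is a stage $f_1\in\mathcal U$ all of whose base orbits meet the projection of $O_k$.
2. By (ii)–(iv), applied to $f_1$ with $O=O_k$ and $\varepsilon=1/(2k)$, there is a stage $f_2\in\mathcal U$ such that $(f_2,\mathcal M^*(f_2))$ has property $\mathsf P_k$.
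3. By (i), there are stages $f^{(i)}\to f_2$ such that every measure in $\mathcal M(f^{(i)})$ is within $1/i$ of $\mathcal M^*(f_2)$.

By the claim, $f^{(i)}\in\mathcal U\cap\mathcal O_k$ for large $i$. This proves density.

By Baire's theorem, $\mathcal K\cap\bigcap_k\mathcal O_k$ is dense in $\mathcal K$. Some stage is isotopic to the identity, and isotopy classes are open. So this intersection contains a diffeomorphism $f$ isotopic to the identity.

The set $\mathcal M(f)$ has diameter zero, so $f$ is uniquely ergodic. Its invariant measure charges every $O_k$ and therefore has full support. Every nonempty compact invariant set carries an invariant probability, so every such set equals $M$. Thus $f$ is minimal. Finally, the variational principle gives $h_{\rm top}(f)<h+1/k$ for all $k$. Together with (15), this gives $h_{\rm top}(f)=h$. ∎
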